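\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}

\DeclareMathOperator{\CH}{CH}
\newcommand{\PP}{{\mathbb{P}}}
\newcommand{\Aff}{{\mathbb{A}}}
\newcommand{\Gm}{{\mathbb{G}_m}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\CC}{{\mathbb{C}}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{notation}[definition]{Notation}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\begin{document}
\title{\textbf{Smooth hypersurfaces with universally trivial Chow groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle {\footnotesize \emph{\textbf{Abstract.---} A smooth complex hypersurface $X$ in $\PP^N$ is called $c$-trivial if the degree map $\CH_i(X_K)\to\ZZ$ is bijective for all $i<c$ and all fields $K\supset\CC$. For a hypersurface of degree $d\geq 3$, this forces $N\geq cd$. For all $c$ and $d$, we construct $c$-trivial hypersurfaces of degree $d$ in $\PP^N$ as soon as $N\geq 2c(d-1)$. They admit a generalized decomposition of the diagonal with integer coefficients. We lower the bound to $c(3d+1)/2+1$ for large primes $d$, and to $6c-1$ for $d=4$. In particular, there is a smooth quartic fourfold with an integral decomposition of the diagonal. \\ \\
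\indent \textbf{MSC.---} 14C15, 14C25, 14J70, 14E08}}
\\ ${}$

\section{Introduction}

Let $X$ be a smooth complex hypersurface of degree $d$ in $\PP^N$. The conjectures of Bloch and Beilinson predict that $\CH_i(X)\otimes\QQ=\QQ$ for $0\leq i<c$ whenever $N\geq cd$. In \cite{Par}, \cite{ELV} and \cite{Otw}, this conclusion is proved for much larger values of $N$. In \cite{Voi1}, Voisin constructed special hypersurfaces for which it holds in the predicted range. In this paper, we study the corresponding existence problem with integer coefficients.

With rational coefficients, the statement over $\CC$ implies the same statement over every larger field, and this yields a decomposition of the diagonal (see \cite{BS} and \cite{Par}). With integer coefficients, the larger fields have to be included from the start. So we call $X$ $c$-trivial if the degree map $\CH_i(X_K)\to\ZZ$ is bijective for $0\leq i<c$ and all fields $K\supset\CC$. For $c=1$, this means that $X$ has an integral decomposition of the diagonal, which is a necessary condition for stable rationality. For arbitrary $c$, it implies that the generalized decomposition of the diagonal needs no denominator. Such denominators are the torsion orders studied in \cite{CL} and \cite{Sch}.

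One can not hope for a result on all smooth hypersurfaces. After the work in \cite{CTP} and \cite{Tot}, it has recently been proved that a very general hypersurface of degree $d\geq 4$ and of positive dimension is not even $1$-trivial, no matter how large $N$ is (see \cite{Hot} for $d\geq 5$, and \cite{BBPZ} and \cite{LX} for $d=4$). The problem is therefore whether $c$-trivial smooth hypersurfaces of a given degree exist at all, and if so, how close to the range $N\geq cd$ they can be found.

We prove that they exist for all $c\geq 1$ and $d\geq 3$ in every $\PP^N$ with
$$N\geq 2c(d-1).$$
The equations are explicit. Since $N\geq cd$ is necessary, the bound is within a factor $2$ of the best possible one, uniformly in $c$ and $d$. Moreover, every smooth hypersurface of degree $d$ is a linear section of one of our examples.

In two cases we obtain more. If $d\geq 5$ is a prime, then $N\geq c(3d+1)/2+1$ suffices, so the factor $2$ can be replaced asymptotically by $3/2$. If $d=4$, then $N\geq 6c-1$ suffices. For instance, the smooth quartic fourfold
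$$x_1^3y_1+y_1^4+x_2^3y_2+y_2^4+x_3^3y_3+y_3^4=0$$
has an integral decomposition of the diagonal. We do not determine the smallest possible $N$. In particular, the case of quartic threefolds remains open. Neither do we claim that the examples are stably rational. \\

The closest earlier results concern cubics and $c=1$. Voisin proved that special cubic threefolds and fourfolds have an integral decomposition of the diagonal \cite{Voi3}. Colliot-Th\'el\`ene proved this for smooth cubics of dimension at least two whose equation is a sum of forms in disjoint sets of at most three variables \cite{CT}. We are not aware of published examples of degree $d\geq 4$.

As in \cite{CT}, we use equations with separated variables and we show that a group is annihilated by two coprime integers. Our hypersurfaces have many reflections of order $d-1$, whose centers are inner Galois points in the sense of \cite{Yos}, and many automorphisms of order $d$. Decomposing the Chow groups into eigenspaces, the first group leaves only torsion dividing a power of $d-1$, and the second one only torsion dividing a power of $d$. The use of characters having a subsequence with sum zero is familiar from the inductive structure of Fermat varieties \cite{SK}. The count of curves in the case of prime degree is a variant of Roitman's count of lines with maximal contact \cite{Roi}. \\

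In Section \ref{section def}, we give the definitions and reduce the problem to the vanishing of $\CH_0$ for the affine level sets of a form (Lemma \ref{lem add} and Proposition \ref{prop close}). Section \ref{section null} contains two families of forms with this property after inverting one integer (Propositions \ref{prop diag} and \ref{prop binary}). We combine them in Section \ref{section main} to obtain the main result (Theorem \ref{theorem main}). Sections \ref{section quartic} and \ref{section prime} deal with quartics and with hypersurfaces of prime degree.

\section{Definition and first results} \label{section def}

\begin{notation}
All fields contain $\CC$ and all schemes are quasi-projective over such a field. The letter $R$ denotes a subring of $\QQ$, and we write $\CH_i(V)_R=\CH_i(V)\otimes R$. If $\Phi\in K[x_1,\ldots,x_m]$ and $b$ belongs to a field $L\supset K$, then $V_b(\Phi)$ is the subscheme of $\Aff^m_L$ with equation $\Phi=b$. We write $\Phi_1\oplus\Phi_2$ for the sum of two polynomials in disjoint sets of variables.

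A complex form of degree $d\geq 2$ is called \textit{nonsingular} if the origin is its only critical point. If $\Phi_1$ and $\Phi_2$ are nonsingular of degree $d$, then so is $\Phi_1\oplus\Phi_2$. The forms $y^d$ and $x^{d-1}y+y^d$ are nonsingular.
\end{notation}

\begin{definition}
Let $c\geq 1$. A smooth hypersurface $X\subset\PP^N_{\CC}$ is \textit{$c$-trivial} if the map $\deg:\CH_i(X_K)\to\ZZ$ is bijective for all $0\leq i<c$ and all fields $K\supset\CC$.
\end{definition}

We will often use the localization sequence
$$\CH_i(Z)\to\CH_i(V)\to\CH_i(V\setminus Z)\to 0$$
for a closed subscheme $Z\subset V$, together with the following standard facts.

\begin{lemma}\label{lem tools}
Let $V$ be a scheme.
\begin{enumerate}
\item[(i)] If $V$ is an open subscheme of a product $\Aff^1\times T$, then $\CH_0(V)=0$.
\item[(ii)] Let $V\to T$ be a morphism, let $Z\subset V$ be a subvariety of dimension $i$ and let $t$ be the generic point of the closure $Y$ of its image. If $\CH_{i-\dim Y}(V_t)_R=0$, then the class of $Z$ in $\CH_i(V)_R$ is represented by a cycle lying over a proper closed subset of $Y$. In particular, if $\CH_i(V_t)_R=0$ for all points $t\in T$ and all $i<c$, then $\CH_i(V)_R=0$ for all $i<c$.
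\item[(iii)] Let a finite group $H$ act on $V$, with quotient map $\pi:V\to V/H$. If $\alpha\in\CH_i(V)_R$ satisfies $\pi_*\alpha=0$, then $\sum_{g\in H}g_*\alpha=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from homotopy invariance and localization. For (ii), the group $\CH_{i-\dim Y}(V_t)$ is the direct limit of the groups $\CH_i(V\times_TU)$, where $U$ runs through the nonempty open subsets of $Y$ (see \cite[Appendix to Lecture 1]{Blo}). Now use localization, and induction on $\dim Y$ for the last assertion. For (iii), there is a homomorphism $\pi^*$ with $\pi^*\pi_*=\sum_{g\in H}g_*$ (see \cite[Example 1.7.6]{Ful}; its definition involves no denominators).
\end{proof}

The next proposition is the usual argument from \cite{BS} and \cite{Par}.

\begin{proposition}\label{prop dec}
Let $X\subset\PP^N$ be a $c$-trivial hypersurface of degree $d\geq 3$, with $N\geq 2$. Let $h$ be the hyperplane class and let $\lambda_i\in\CH_i(X)$ be the class of degree $1$ for $0\leq i<c$. Then
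\begin{equation}\label{eq dec}
\Delta_X=\sum_{i=0}^{c-1}h^i\times\lambda_i+\Gamma\quad\text{in }\CH_{N-1}(X\times X),
\end{equation}
where $\Gamma$ is supported on $W\times X$ for a closed subset $W\subset X$ of codimension at least $c$. Moreover, $N\geq cd$.
\end{proposition}

\begin{proof}
Let $Y\subset X$ be a subvariety of codimension $i<c$. An $(N-1)$-cycle on $Y\times X$ restricts to an $i$-cycle on $X_{\CC(Y)}$, whose class is a multiple of $\lambda_i$. So the cycle is equivalent to a multiple of $Y\times\lambda_i$ plus a cycle lying over a proper closed subset of $Y$. Starting from the diagonal, we obtain $\Delta_X=\sum_{i<c}Z_i\times\lambda_i+\Gamma$, with $Z_i$ of codimension $i$ and $\Gamma$ as required. Let both sides act on $h^i$, pulling back from the second factor and pushing forward to the first one. The contribution of $\Gamma$ is a class of codimension $i<c$ supported on $W$, so it vanishes. We find $Z_i=h^i$.

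Assume $N<cd$, and let $q$ be the smallest integer with $(q+1)d\geq N+1$. Then $q<c$. By Griffiths' theorem (see \cite[Chapter 6]{Voi2}), the primitive part of $H^{N-1-q,q}(X)$ is the piece of degree $(q+1)d-N-1$ of the Jacobian ring. This degree lies between $0$ and $d-1\leq(N+1)(d-2)$, so there is a primitive class $\alpha\neq 0$ of this type. The class $\Gamma^*\alpha$ has the same type and is supported in codimension $c>q$, hence it is zero. Now \eqref{eq dec} shows that $\alpha$ is a multiple of a power of $h$, a contradiction.
\end{proof}

Our examples are assembled from forms with the following property.

\begin{definition}
A polynomial $\Phi$ with coefficients in a field $K$ is \textit{$R$-null} if $\CH_0(V_b(\Phi))_R=0$ for all fields $L\supset K$ and all $b\in L$.
\end{definition}

\begin{lemma}\label{lem add}
Let $\Phi=\Phi_1\oplus\ldots\oplus\Phi_c$, where each $\Phi_j$ is $R$-null. Then $\CH_i(V_b(\Phi))_R=0$ for all $i<c$ and all $b$.
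\end{lemma}

\begin{proof}
For $c=1$ this is the definition, and we use induction on $c$. Write $\Psi=\Phi_2\oplus\ldots\oplus\Phi_c$ and $V=V_b(\Phi)$, and consider the projection $V\to\Aff^m$ to the variables of $\Phi_1$. Its fibers are level sets of $\Psi$. If $Y\subset\Aff^m$ has positive dimension and $i<c$, then $i-\dim Y<c-1$. So by Lemma \ref{lem tools}(ii) and the induction hypothesis, $\CH_i(V)_R$ is generated by subvarieties $Z$ lying over closed points $P\in\Aff^m$.

Let $L$ be the residue field of $P$ and let $a=\Phi_1(P)\in L$. Then $[Z]$ is the image of the exterior product $[P]\times[Z]$ under the finite morphism
$$V_a(\Phi_1)\times_LV_{b-a}(\Psi)\longrightarrow V.$$
Since $[P]=0$ in $\CH_0(V_a(\Phi_1))_R$, we get $[Z]=0$.
\end{proof}

We now pass from affine to projective hypersurfaces. Smoothness plays no role in this step.

\begin{proposition}\label{prop close}
Let $\Phi_1,\ldots,\Phi_c$ be complex $R$-null forms of degree $d$, let $G(z_1,\ldots,z_s)$ be a nonzero complex form of degree $d$ and let $X$ be the projective hypersurface defined by $\Phi_1\oplus\ldots\oplus\Phi_c\oplus G$. Let $K$ be a field and let $0\leq i<c$.
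\begin{enumerate}
\item[(i)] If $d$ is invertible in $R$, then $\deg:\CH_i(X_K)_R\to R$ is injective.
\item[(ii)] If $s\geq 2$, then $\deg:\CH_i(X_K)_R\to R$ is bijective.
\end{enumerate}
\end{proposition}

\begin{proof}
We extend scalars to $K$ and omit it from the notation. Write $\Phi(x_1,\ldots,x_m)=\Phi_1\oplus\ldots\oplus\Phi_c$ and let $X_0\subset X$ be given by $z=0$. The fibers of the projection $X\setminus X_0\to\PP^{s-1}$ are level sets of $\Phi$. By Lemma \ref{lem add} and Lemma \ref{lem tools}(ii), the map
\begin{equation}\label{eq surj}
\CH_i(X_0)_R\longrightarrow\CH_i(X)_R
\end{equation}
is surjective.

(i) We can assume $G(1,0,\ldots,0)=1$. Let $X_1\subset X$ be given by $z_2=\ldots=z_s=0$, so $X_1$ has equation $\Phi+z_1^d=0$. The group $\mu_d$ acts on $z_1$, it fixes $X_0$ pointwise and the quotient map is the projection $\pi:X_1\to\PP^{m-1}$. If $\alpha\in\CH_i(X_1)_R$ comes from $X_0$ and has degree zero, then $\pi_*\alpha=0$. Lemma \ref{lem tools}(iii) gives $d\alpha=0$, hence $\alpha=0$. We conclude using \eqref{eq surj}.

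(ii) We use induction on $c$. Since $s\geq 2$, there is a complex point $Q\in X$ with $x=0$. The cone $J$ over $X_0$ with vertex $Q$ lies in $X$, so $\CH_i(J)_R\to\CH_i(X)_R$ is surjective by \eqref{eq surj}. The complement $J\setminus\{Q\}$ is a line bundle over $X_0$. Therefore $\CH_0(J)$ is generated by $Q$, which settles the case $i=0$. For $i\geq 1$, taking cones defines a surjection $\CH_{i-1}(X_0)\to\CH_i(J)$ preserving degrees. An $R$-null form in at least one variable is either zero or involves at least two variables. If $\Phi_c\neq0$, the induction hypothesis applies to $X_0$, with $\Phi_c$ in the role of $G$. If $\Phi_c=0$, the same is true, because the present argument only uses that $G$ has a nontrivial zero. Hence $\deg$ is bijective on $\CH_{i-1}(X_0)_R$, and the statement follows.
\end{proof}

\section{Diagonal forms and sums of binary forms} \label{section null}

\begin{notation}
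Let $e\geq 2$, let $\zeta$ be a primitive $e$th root of unity and assume $1/e\in R$. We identify the characters of $\mu_e^k$ with the sequences $\chi=(\chi_1,\ldots,\chi_k)$ in $\ZZ/e$. If $\mu_e^k$ acts on a scheme $V$, then $\CH_0(V)\otimes R[\zeta]$ is the direct sum of its eigenspaces $\CH_0(V)^{\chi}$. Unless stated otherwise, we take $R=\ZZ[1/e]$.
\end{notation}

For an invariant closed subscheme, the localization sequence stays exact on each eigenspace. We have two further rules.
\begin{enumerate}
\item[(a)] If the $j$th factor $\mu_e$ acts trivially on $V$ and $\chi_j\neq 0$, then $\CH_0(V)^\chi=0$.
\item[(b)] If $\chi$ is trivial on a subgroup $H$ and the map $\CH_0(V)_R\to\CH_0(V/H)_R$ is zero, then $\CH_0(V)^\chi=0$.
\end{enumerate}
The first one is clear and the second one follows from Lemma \ref{lem tools}(iii).

We say that $\chi$ \textit{has a zero sum} if $\sum_{j\in S}\chi_j=0$ for some nonempty subset $S\subset\{1,\ldots,k\}$. The following lemma is classical.

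\begin{lemma}\label{lem zero}
Every sequence of length $e$ in $\ZZ/e$ has a zero sum. If $e\geq 3$ and a sequence of length $e-1$ has no zero sum, then all its terms are equal to the same generator of $\ZZ/e$.
\end{lemma}

\begin{proof}
If $\chi$ has no zero sum, then the partial sums $0,\chi_1,\chi_1+\chi_2,\ldots$ are distinct, so its length is at most $e-1$. In case of equality they exhaust $\ZZ/e$, so $\chi_2$ is one of them. The only possibility which does not produce a zero sum is $\chi_2=\chi_1$. Reordering the terms, we see that all of them are equal, and their multiples exhaust $\ZZ/e$.
\end{proof}

\begin{lemma}\label{lem step}
Let $k\geq 2$, let $a_1,\ldots,a_k\in K^*$ and let $V\subset\Aff^k_K$ be given by $\sum_ja_js_j^e=b$, with the natural action of $\mu_e^k$. If $\chi$ has a zero sum, then $\CH_0(V)^\chi=0$.
\end{lemma}

\begin{proof}
If $\chi_j=0$ for some $j$, we apply rule (b) to the $j$th factor, since the quotient of $V$ by this factor is $\Aff^{k-1}$.

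So assume that all $\chi_j$ are nonzero and that $\chi_1+\ldots+\chi_l=0$. Then $l\geq 2$. By rule (a), we can replace $V$ by the open subset $V^\circ$ where $s_1\cdots s_l\neq 0$. The character $\chi$ is trivial on the diagonal subgroup $H\cong\mu_e$ of the first $l$ factors. In the coordinates $v=s_1^e$ and $p_j=s_j/s_1$ for $2\leq j\leq l$, the quotient $V^\circ/H$ is the subscheme of $\Gm\times\mathbb{G}_m^{l-1}\times\Aff^{k-l}$ with equation
$$v\alpha=\beta,\qquad\text{where }\ \alpha=a_1+\sum_{j=2}^la_jp_j^e\ \text{ and }\ \beta=b-\sum_{j>l}a_js_j^e.$$
The part where $\alpha=0$ is a product with $\Gm$, since $v$ is free. The part where $\alpha\neq 0$ is isomorphic to an open subset of $\mathbb{G}_m^{l-1}\times\Aff^{k-l}$. By Lemma \ref{lem tools}(i), both parts have $\CH_0=0$. Hence $\CH_0(V^\circ/H)=0$, and we apply rule (b).
\end{proof}

\begin{proposition}\label{prop diag}
For $e\geq 2$ and arbitrary $a_1,\ldots,a_e\in K$, the form $a_1s_1^e+\ldots+a_es_e^e$ is $\ZZ[1/e]$-null.
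\end{proposition}

\begin{proof}
If some $a_j$ is zero, then every level set is a product with $\Aff^1$. Otherwise, combine Lemma \ref{lem zero} and Lemma \ref{lem step}.
\end{proof}

\begin{example}
Let $X$ be the Fermat hypersurface of degree $d$ in $\PP^N$, with $N\geq cd$. By Proposition \ref{prop diag} and Proposition \ref{prop close}(i), every class of degree zero in $\CH_i(X_K)$ with $i<c$ is annihilated by a power of $d$. So in the whole range allowed by Proposition \ref{prop dec}, only the primes dividing $d$ can prevent $X$ from being $c$-trivial.
\end{example}

If we allow binary forms, we can save one summand.

\begin{proposition}\label{prop binary}
Let $d\geq 3$ and let $\varphi_1,\ldots,\varphi_{d-1}$ be nonsingular complex forms of degree $d$, each in one or two variables. Assume that $\varphi_1$ is binary. Then $\varphi_1\oplus\ldots\oplus\varphi_{d-1}$ is $\ZZ[1/d]$-null.
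\end{proposition}

\begin{proof}
Let $V$ be the level set with value $b$. The group $\mu_d^{d-1}$ acts on $V$, where the $j$th factor multiplies all variables of $\varphi_j$. If $\varphi_j$ is binary, then its zero set is a finite union of lines, so the locus $\varphi_j=0$ in $V$ is a finite union of products with $\Aff^1$. These have $\CH_0=0$. Hence we can replace $V$ by the open subset where all binary summands are nonzero.

For a binary summand, choose coordinates $(x_j,y_j)$ such that $y_j$ divides $\varphi_j$. Then $y_j$ is invertible on $V$, and we put $t_j=x_j/y_j$ and $a_j=\varphi_j(t_j,1)$. For the other summands, write $\varphi_j=y_j^d$ and put $a_j=1$. The equation of $V$ becomes
$$a_1y_1^d+\ldots+a_{d-1}y_{d-1}^d=b.$$
The fibers of the map defined by the functions $t_j$ are invariant open subsets of hypersurfaces as in Lemma \ref{lem step}. Every closed point lies in such a fiber, so $\CH_0(V)^\chi=0$ if $\chi$ has a zero sum.

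By Lemma \ref{lem zero}, we are left with the case where all $\chi_j$ are equal and nonzero. By rule (a), we can assume that all $y_j$ are invertible on $V$. The character $\chi$ is trivial on the subgroup $H\subset\mu_d^{d-1}$ of elements whose entries have product $1$. The quotient $\mathbb{G}_m^{d-1}/H$ is the torus $\mathbb{T}$ with coordinates $u_j=y_j^d$ and $w=y_1\cdots y_{d-1}$, subject to $w^d=u_1\cdots u_{d-1}$. Write $t=t_1$. After rescaling $x_1$, we have
$$a_1=(t-\rho_1)\cdots(t-\rho_{d-1})$$
with $\rho_j\in\CC$. Consider the coordinate transformation
$$v_1=(t-\rho_1)a_1u_1,\qquad v_j=\frac{t-\rho_1}{t-\rho_j}\,u_j\quad(2\leq j\leq d-1),\qquad w'=(t-\rho_1)w.$$
We have $v_1\cdots v_{d-1}=(t-\rho_1)^du_1\cdots u_{d-1}=w'^d$, so this is an automorphism of $\{a_1\neq 0\}\times\mathbb{T}$. After multiplication by $t-\rho_1$, the equation $\sum_ja_ju_j=b$ of $V/H$ turns into
\begin{equation}\label{eq linear}
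v_1+\sum_{j=2}^{d-1}a_jv_j(t-\rho_j)=b(t-\rho_1).
\end{equation}
Thus $V/H$ is an open subscheme of the scheme $W\subset\Aff^1\times\mathbb{T}\times T$ defined by \eqref{eq linear}, where $T$ is the space of the remaining coordinates $t_j$. Equation \eqref{eq linear} has the form $t\alpha=\beta$, with $\alpha$ and $\beta$ functions on $\mathbb{T}\times T$. The part of $W$ where $\alpha=0$ is a product with $\Aff^1$, and the part where $\alpha\neq 0$ is isomorphic to an open subset of $\mathbb{T}\times T$. Hence $\CH_0(W)=0$, so $\CH_0(V/H)=0$ and rule (b) applies.
\end{proof}

\section{Hypersurfaces of arbitrary degree} \label{section main}

\begin{notation}\label{not X}
Let $d\geq 3$, $c\geq 1$ and $r=c(d-1)$. Let $G(z_1,\ldots,z_s)$ be a nonsingular form of degree $d$, where $s=0$ is allowed. We write $X_{d,c}(G)$ for the smooth hypersurface in $\PP^{2r+s-1}$ with equation
$$\sum_{j=1}^r\left(x_j^{d-1}y_j+y_j^d\right)+G(z_1,\ldots,z_s)=0.$$
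\end{notation}

\begin{lemma}\label{lem galois}
Let $X=X_{d,c}(G)$, let $K$ be a field and let $0\leq i<c$. Then $\deg:\CH_i(X_K)\to\ZZ$ is surjective, and every element of its kernel is annihilated by a power of $d-1$.
\end{lemma}

\begin{proof}
The equations $y=z=0$ define a linear space $\Lambda\subset X$ of dimension $r-1\geq c-1$, so the degree map is surjective. Every fiber of the projection $X_K\setminus\Lambda_K\to\PP^{r+s-1}_K$ is a level set of a form $\sum_{j=1}^ra_jx_j^{d-1}$ over some field. By Proposition \ref{prop diag} with $e=d-1$, this form is a sum of $c$ forms in disjoint sets of variables which are $\ZZ[1/(d-1)]$-null. By Lemma \ref{lem add} and Lemma \ref{lem tools}(ii), the map $\CH_i(\Lambda_K)\to\CH_i(X_K)$ becomes surjective after inverting $d-1$. This proves the statement on the kernel.
\end{proof}

\begin{theorem}\label{theorem main}
If $s\geq 1$, then $X_{d,c}(G)$ is $c$-trivial. In particular, for all $d\geq 3$, $c\geq 1$ and $N\geq 2c(d-1)$, there exists a smooth $c$-trivial hypersurface of degree $d$ in $\PP^N$.
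\end{theorem}

\begin{proof}
Let $X=X_{d,c}(G)$ and let $\alpha\in\CH_i(X_K)$ be a class of degree zero, with $i<c$. Divide the $r$ binary forms into $c$ groups of $d-1$. By Proposition \ref{prop binary}, the sum of each group is $\ZZ[1/d]$-null. Since $G\neq 0$, Proposition \ref{prop close}(i) shows that $\alpha$ is annihilated by a power of $d$. By Lemma \ref{lem galois}, it is also annihilated by a power of $d-1$, so $\alpha=0$. The same lemma gives the surjectivity of the degree map.

For the second statement, take $s=N+1-2c(d-1)$ and $G=z_1^d+\ldots+z_s^d$.
\end{proof}

Since $G$ is arbitrary, we also obtain the following.

\begin{corollary}
Every smooth hypersurface of degree $d\geq 3$ is a linear section of codimension $2c(d-1)$ of a smooth $c$-trivial hypersurface.
\end{corollary}

\section{Special case : quartic hypersurfaces} \label{section quartic}

For $d=4$, the form $G$ can be omitted.

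\begin{theorem}\label{theorem quartic}
The hypersurface $X_{4,c}(G)$ is $c$-trivial for all $s\geq 0$. So there exists a smooth $c$-trivial quartic in $\PP^N$ for all $N\geq 6c-1$. In particular, smooth quartics with an integral decomposition of the diagonal exist in every dimension at least $4$.
\end{theorem}

The reason is that binary quartics have extra involutions.

\begin{proposition}\label{prop quartic}
If $\varphi_1$ and $\varphi_2$ are nonsingular complex binary quartics, then $\varphi_1\oplus\varphi_2$ is $\ZZ[1/2]$-null.
\end{proposition}

\begin{proof}
In suitable coordinates, a nonsingular binary quartic is $\varphi=x^4+2\lambda x^2y^2+y^4$. The group $\mu_2^2$ of sign changes acts on $U=\{\varphi\neq 0\}\subset\Aff^2$. We claim that for each of its three subgroups $H$ of order $2$, the quotient $U/H$ is an open subset of a plane with coordinates $(t,w)$ such that
\begin{equation}\label{eq square}
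\varphi=a(t)w^2+a'(t).
\end{equation}
If $H$ changes the sign of $y$ only, take $t=x$ and $w=y^2+\lambda x^2$, so $\varphi=w^2+(1-\lambda^2)t^4$. The case where $H$ changes the sign of $x$ only is similar. If $H=\{\pm 1\}$, choose new linear coordinates $(x',y')$ such that $y'$ divides $\varphi$, and take $t=x'/y'$ and $w=y'^2$. Then \eqref{eq square} holds with $a'=0$.

Let $V$ be a level set of $\varphi_1\oplus\varphi_2$. As in the proof of Proposition \ref{prop binary}, we can replace $V$ by the open subset where $\varphi_1\varphi_2\neq 0$. Each character of $\mu_2^2\times\mu_2^2$ is trivial on a product $H_1\times H_2$ of two subgroups of order $2$. By \eqref{eq square}, the fibers of the map $(t_1,t_2)$ on $V/(H_1\times H_2)$ are open subsets of level sets of forms $a_1w_1^2+a_2w_2^2$. Proposition \ref{prop diag} with $e=2$ gives $\CH_0(V/(H_1\times H_2))\otimes\ZZ[1/2]=0$. By rule (b), all eigenspaces vanish.
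\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem quartic}]
The equation of $X=X_{4,c}(G)$ contains $3c$ binary quartics. Arrange $2c$ of them in pairs. By Proposition \ref{prop quartic}, this gives $c$ forms which are $\ZZ[1/2]$-null. The remaining $c$ binary quartics together with $G$ give a nonzero form. By Proposition \ref{prop close}(i), a class of degree zero in $\CH_i(X_K)$ with $i<c$ is annihilated by a power of $2$. By Lemma \ref{lem galois}, it is annihilated by a power of $3$, and the degree map is surjective.
\end{proof}

\begin{remark}
For a quartic threefold $X$ with equation $\varphi_1\oplus\varphi_2\oplus z^4=0$, the same argument shows that the zero-cycles of degree zero on $X_K$ are $2$-primary torsion. Lemma \ref{lem galois} needs three binary summands, so it does not apply. We do not know whether some smooth quartic threefold is $1$-trivial.
\end{remark}

\section{Special case : hypersurfaces of prime degree} \label{section prime}

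In Lemma \ref{lem galois}, we kept the variables $y_j$ fixed. If the degree is a prime, we can move them as well, and about half of the variables $x_j$ become superfluous.

\begin{theorem}\label{theorem prime}
Let $p\geq 5$ be a prime and let $c\geq 1$. For all $N\geq c(3p+1)/2+1$, there exists a smooth $c$-trivial hypersurface of degree $p$ in $\PP^N$.
\end{theorem}

Let $r=(p+3)/2$, so $r\leq p-1$. Consider the nonsingular form
$$\Phi=\sum_{j=1}^rx_j^{p-1}y_j+\sum_{j=1}^{p-1}y_j^p$$
in $(3p+1)/2$ variables.

\begin{proposition}\label{prop prime}
The form $\Phi$ is $\ZZ$-null.
\end{proposition}

\begin{proof}
By Proposition \ref{prop binary}, the form $\Phi$ is $\ZZ[1/p]$-null. So it suffices to show that it is $R$-null for the local ring $R=\ZZ_{(p)}$. Let $V=V_b(\Phi)$. The group $\mu_{p-1}^r$ acts on the variables $x_j$, and its order is invertible in $R$. We identify it with $(\ZZ/(p-1))^r$ by choosing a primitive root of unity. Fix a character $\chi$, let
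$$H=\Big\{v\in(\ZZ/(p-1))^r\ \Big|\ \sum_j\chi_jv_j=0\Big\}$$
be its kernel and let $\pi:V\to V/H$ be the quotient map. By rule (b), we have to prove that $\pi_*[P]=0$ in $\CH_0(V/H)_R$ for every closed point $P\in V$.

If the origin belongs to $V$, then so does the $x_1$-axis, and the class of the origin is zero. All other points of $V$ are smooth, so their classes can be moved into the dense open subset $x_1\cdots x_r\neq 0$. Extending scalars to the residue field, we can therefore assume that $P=(\xi,\eta)$ is a rational point over the ground field $K$, with all $\xi_j\neq 0$. We will find an affine line in $V/H$ through $\pi(P)$ over an extension of degree prime to $p$.

Form a sequence in which each of $\chi_1,\ldots,\chi_r$ is repeated $p-2$ times. Since $r\leq p-1$, its length $r(p-2)$ is at least $(r-1)(p-1)$. By Lemma \ref{lem zero}, it contains $r-1$ disjoint nonempty subsequences with sum zero. This gives nonzero vectors $v_k=(v_{k1},\ldots,v_{kr})$ of nonnegative integers, for $1\leq k\leq r-1$, whose classes belong to $H$ and which satisfy
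\begin{equation}\label{eq bound}
\sum_{k=1}^{r-1}v_{kj}\leq p-2\qquad(1\leq j\leq r).
\end{equation}

Introduce unknowns $\alpha_1,\ldots,\alpha_{(p-1)/2}$ and $\beta_1,\ldots,\beta_{r-1}$. There are exactly $p$ of them. Consider the power series in $t$ given by
$$x_j(t)=\xi_j\prod_{k=1}^{r-1}(1+\beta_kt)^{v_{kj}/(p-1)},$$
$$y_{2l-1}(t)=\eta_{2l-1}+\alpha_lt,\qquad y_{2l}(t)=\eta_{2l}-\alpha_lt.$$
By \eqref{eq bound}, each $x_j(t)^{p-1}y_j(t)$ is a polynomial of degree at most $p-1$ in $t$. The same holds for $\sum_jy_j(t)^p$, because $p$ is odd and the terms of degree $p$ cancel in pairs. Hence
$$\Phi(x(t),y(t))=b+\sum_{n=1}^{p-1}E_n(\alpha,\beta)\,t^n,$$
where $E_n$ is homogeneous of degree $n$ (possibly zero). The common zero locus of $E_1,\ldots,E_{p-1}$ in $\PP^{p-1}_K$ carries a zero-cycle of degree $(p-1)!$, namely the localized top Chern class (see \cite[Proposition 14.1]{Ful}). So there is a solution $(\alpha,\beta)\neq(0,0)$ over a finite extension $K'$ of $K$ of degree prime to $p$. Fix such a solution.

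The ring of $H$-invariant polynomials is spanned by monomials. If $x^my^{m'}$ is invariant, then $p-1$ divides $\sum_jm_jv_{kj}$ for all $k$, since the class of $v_k$ belongs to $H$. Therefore $x(t)^my(t)^{m'}$ is a polynomial in $t$. We obtain a morphism
$$\gamma:\Aff^1_{K'}\longrightarrow(V/H)_{K'}$$
with $\gamma(0)=\pi(P)$. It is not constant. Indeed, if some $\alpha_l$ is nonzero, then $y_{2l}(t)$ is not constant. If some $\beta_k$ is nonzero, then $x_j(t)^{p-1}$ is not constant for every $j$ with $v_{kj}>0$.

A nonconstant morphism from the affine line to an affine scheme is finite. Since $\CH_0(\Aff^1_{K'})=0$, pushing forward along $\gamma$ and then to $V/H$ gives $[K':K]\,\pi_*[P]=0$. As $[K':K]$ is invertible in $R$, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem prime}]
Let $s=N+1-c(3p+1)/2$, so $s\geq 2$. Take $c$ copies of $\Phi$ and consider the smooth hypersurface in $\PP^N$ defined by
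$$\Phi\oplus\ldots\oplus\Phi\oplus(z_1^p+\ldots+z_s^p).$$
It is $c$-trivial by Proposition \ref{prop prime} and Proposition \ref{prop close}(ii), applied with $R=\ZZ$.
\end{proof}

\end{document}
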